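\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newcommand\FF{\mathbb{F}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\Ee{\mathcal E}
\newcommand\Ff{\mathcal F}
\newcommand\Hh{\mathcal H}
\newcommand\supp{\operatorname{supp}}
\newcommand\Ind{\operatorname{Ind}}
\newcommand\Iso{\operatorname{Iso}}
\newcommand\id{\operatorname{id}}
\newcommand{\go}{G^{(0)}}
\newcommand{\inv}{^{-1}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{claim}[theorem]{Claim}

\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}

\numberwithin{equation}{section}

\title[Simplicity for locally compact groupoids]{Simplicity of $C^*$-algebras associated to locally compact groupoids}
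\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterise the second-countable, locally compact, Hausdorff groupoids with Haar system whose
full $C^*$-algebras are simple. The three conditions found by Brown, Clark, Farthing and Sims for
\'etale groupoids remain necessary, and they become sufficient when supplemented by a recurrence
condition on representations of the isotropy groups. The new condition follows from the others for
Lie groupoids and for actions of almost connected groups, but not for actions of amenable totally
disconnected groups. We also construct a non-amenable, principal, \'etale groupoid whose full
$C^*$-algebra is simple.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a second-countable, locally compact, Hausdorff groupoid with a Haar system. For \'etale
$G$, Brown, Clark, Farthing and Sims proved that $C^*(G)$ is simple exactly when $C^*(G)=C^*_r(G)$
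and $G$ is topologically principal and minimal \cite[Theorem~5.1]{BCFS}. Actions of discrete
groups had been treated by Archbold and Spielberg \cite{AS}. The \'etale theory has since been
extended to non-Hausdorff groupoids \cite{CEPSS,KM}, and simplicity of the reduced $C^*$-algebra of
an \'etale groupoid has also been characterised \cite{KKLRU,Bol}.

Much less is known when $G$ is not \'etale, for instance when it comes from an action of a
non-discrete group. Renault showed that $C^*_r(G)$ is simple if $G$ is minimal and its isotropy is
\emph{discretely trivial} at some unit \cite[\S4]{Ren91} (see also \cite[\S5]{vWW}). For minimal,
topologically free actions of totally disconnected groups on compact spaces, Arimoto obtained the
same conclusion when some compact open subgroup acts freely \cite[Corollary~3.4]{Ari}. These
conditions are sufficient but, as we shall see, not necessary. We know of no earlier
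characterisation of simplicity for general groupoids, even amenable ones.

In this paper we remove the \'etale hypothesis. We prove that $C^*(G)$ is simple if and only if
$C^*(G)=C^*_r(G)$ and $G$ is topologically principal, minimal and \emph{spectrally recurrent}
(Theorem~\ref{thm:main}). Roughly, the last condition says that an irreducible representation of
the isotropy group at $x$ can be transported along the orbit to a point near $x$ at which the
isotropy in a prescribed compact set fixes a nonzero vector. For \'etale groupoids it follows from
the other conditions, so we recover the theorem of \cite{BCFS}. The same arguments determine when
every ideal of $C^*(G)$ comes from an invariant subset of the unit space
(Corollary~\ref{cor:ideals}).

One might have hoped for a simpler answer, namely that $C^*(G)$ is simple if and only if $G$ is
amenable, topologically principal and minimal. We show that both implications are false. There is
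a minimal action of an amenable group on a compact space which is free on a dense set and whose
crossed product is not simple (Example~\ref{ex:finite}). There is also a principal \'etale groupoid
whose full $C^*$-algebra is simple and contains $C^*(\FF_2)$ (Example~\ref{ex:wcp}). Non-amenable
groupoids with $C^*(G)=C^*_r(G)$ were discovered by Willett \cite{Willett}, and principal ones by
Alekseev and Finn-Sell \cite{AFS}. Their examples are not minimal, and to our knowledge ours is the
first minimal one.

Both halves of the \'etale proof need replacing. To see that simplicity forces $G$ to be
topologically principal, the authors of \cite{BCFS} use an open set of isotropy to write down an
element in the kernel of an orbit representation. In general there need be no such open set
\cite[Example~6.3]{BCFS}. We keep their idea of using orbit representations, but show by a norm
estimate that these are not isometric. For the converse, we no longer have a conditional
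expectation onto $C_0(\go)$. Instead we observe that a unit with trivial isotropy has arbitrarily
small neighbourhoods in $G$ which are open subgroupoids. Spectral recurrence is exactly what is
needed for every representation to have invariant vectors for these subgroupoids.

We fix notation in Section~\ref{sec:prelim} and study the isotropy near a generic unit in
Section~\ref{sec:isotropy}. The main theorem is proved in Section~\ref{sec:Cstar}.
Section~\ref{sec:examples} contains the two examples above and shows that none of our four
conditions is redundant. In Section~\ref{sec:Lie} we deduce that the theorem of \cite{BCFS} holds
unchanged for Lie groupoids and for actions of Lie groups and of almost connected groups. We do not
treat non-Hausdorff groupoids, and for $C^*_r(G)$ we obtain only a sufficient condition for
simplicity.

\section{Preliminaries}\label{sec:prelim}

Throughout, $G$ is a second-countable, locally compact, Hausdorff groupoid with a left Haar system
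$\{\lambda^x : x\in\go\}$. In particular $r$ and $s$ are open maps. Our general reference is
\cite{Toolkit}. For $D,E\subseteq\go$ we write $G_D=s\inv(D)$, $G^E=r\inv(E)$ and
$G_D^E=G_D\cap G^E$, omitting braces around singletons. The orbit of $x$ is $[x]=r(G_x)$, and
$\Iso(G)=\bigcup_x G^x_x$ is the closed subgroupoid of isotropy. The image $\lambda_x$ of
$\lambda^x$ under inversion has support $G_x$, and these measures are right invariant. For
$K\subseteq G$ and $\gamma\in G_x$, note that
\[
\gamma\inv K\gamma=\{\gamma\inv k\gamma : k\in K\cap G^{r(\gamma)}_{r(\gamma)}\}\subseteq G^x_x.
\]

\begin{dfn}\label{dfn:main}
The groupoid $G$ is \emph{minimal} if all of its orbits are dense, and \emph{topologically
principal} if the units $x$ with $G^x_x=\{x\}$ are dense. We call $G$ \emph{spectrally recurrent}
if for every $x\in\go$, every irreducible unitary representation $\sigma$ of $G^x_x$, every compact
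$K\subseteq G$ and every neighbourhood $U$ of $x$ in $\go$, there exist $\gamma\in G_x^U$ and a
vector $v\neq0$ such that
\[
\sigma(h)v=v\quad\text{for all }h\in\gamma\inv K\gamma.
\]
\end{dfn}

\begin{rmk}\label{rmk:Renault}
Following \cite[Definition~4.1]{Ren91}, the isotropy is \emph{discretely trivial} at $y$ if for
each compact $K\subseteq G$ we have $K\cap G^z_z\subseteq\{z\}$ for all $z$ in some neighbourhood of
$y$. This property passes from $s(\gamma)$ to $r(\gamma)$: apply it to $C\inv KC$, where $C$ is a
compact neighbourhood of $\gamma$. So if $G$ is minimal and has one such unit, then such units are
dense. In that case $G$ is topologically principal, and it is spectrally recurrent because we can
arrange that $\gamma\inv K\gamma\subseteq\{x\}$.
\end{rmk}

The space $C_c(G)$ is a $^*$-algebra with $f^*(\gamma)=\overline{f(\gamma\inv)}$ and
\begin{equation}\label{eq:conv}
(f*g)(\gamma)=\int f(\eta)g(\eta\inv\gamma)\,d\lambda^{r(\gamma)}(\eta)
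=\int f(\gamma\alpha\inv)g(\alpha)\,d\lambda_{s(\gamma)}(\alpha).
\end{equation}
Put $\|f\|_I=\sup_x\max\{\lambda^x(|f|),\lambda_x(|f|)\}$. Then $C^*(G)$ is the completion of
$C_c(G)$ in the largest $C^*$-norm $\|\cdot\|$ dominated by $\|\cdot\|_I$. The regular
representation $\Ind_x$ acts on $L^2(G_x,\lambda_x)$ by convolution, and $C^*_r(G)$ is the
completion in the norm $\|f\|_r=\sup_x\|\Ind_x(f)\|$. Since $x\mapsto\|\Ind_x(f)\|$ is lower
semicontinuous, this supremum may be taken over any dense set of units. If $G$ is amenable, then
$C^*(G)=C^*_r(G)$ and this algebra is nuclear \cite{ADR}. For $b\in C_0(\go)$ and $f\in C_c(G)$ we
write $bf$ for the function $\gamma\mapsto b(r(\gamma))f(\gamma)$.

If $D\subseteq\go$ is closed and invariant, then restriction of functions extends to a surjection
$C^*(G)\to C^*(G_D)$. Its kernel $I_D$ is the closure of $C_c(G_{\go\setminus D})$
\cite[Lemma~2.10]{MRW}.

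We use Renault's disintegration theorem \cite{Ren87} in the following form (see
\cite[Theorem~7.8]{MW} or \cite[Chapter~8]{Toolkit}). A Radon measure $\mu$ on $\go$ is
\emph{quasi-invariant} if $\nu=\int\lambda^x\,d\mu(x)$ is equivalent to
$\nu\inv=\int\lambda_x\,d\mu(x)$; we then put $\Delta=d\nu/d\nu\inv$. Let $\pi$ be a nondegenerate
representation of $C^*(G)$ on a separable Hilbert space. Then there are a quasi-invariant measure
$\mu$, a Borel field $(\Hh_x)_{x\in\go}$ of separable Hilbert spaces, and a Borel family of
unitaries $L_\gamma:\Hh_{s(\gamma)}\to\Hh_{r(\gamma)}$ with $L_{\gamma\eta}=L_\gamma L_\eta$ for all
composable pairs, such that, up to unitary equivalence, $\pi$ acts on $\int^\oplus\Hh_x\,d\mu(x)$ by
\begin{equation}\label{eq:disint}
(\pi(f)\xi\mid\zeta)=\int_G f(\gamma)\big(L_\gamma\xi(s(\gamma))\mid\zeta(r(\gamma))\big)
\Delta(\gamma)^{-1/2}\,d\nu(\gamma).
\end{equation}
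The restriction of $L$ to each $G^x_x$ is Borel, and hence is a continuous unitary representation.
By restricting $\mu$ to an invariant Borel set, we may assume that $\Hh_x\ne0$ for almost all $x$.
We then call $D=\supp\mu$ the \emph{support} of $\pi$. It is invariant: if $U$ is open and
$\mu(U)=0$, then $\lambda^x(G_U)$ vanishes for almost all $x$ and is positive on the open set
$r(G_U)$, so $\mu(r(G_U))=0$. By~\eqref{eq:disint} we have $I_D\subseteq\ker\pi$.

\section{The isotropy near a generic unit}\label{sec:isotropy}

Our first lemma provides the open subgroupoids that take over the role played by $\go$ in the
\'etale theory.

\begin{lemma}\label{lem:local}
Suppose that $y\in\go$ has trivial isotropy, and let $K\subseteq G$ be compact.
\begin{enumerate}
\item\label{it:shrink} If $W$ is an open neighbourhood of $y$ in $G$, then
$K\cap G^V_V\subseteq W$ for all sufficiently small neighbourhoods $V$ of $y$ in $\go$.
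\item\label{it:subgpd} If $K$ is a neighbourhood of $y$ in $G$, then for all sufficiently small
open neighbourhoods $V$ of $y$ in $\go$, the set $N=K\cap G^V_V$ is an open subgroupoid of $G$ with
unit space $V$. In particular, $N^z_z=K\cap G^z_z$ is a compact open subgroup of $G^z_z$ for every
$z\in V$.
\end{enumerate}
\end{lemma}
\begin{proof}
The image of $K\setminus W$ under $(r,s)$ is compact and does not contain $(y,y)$, so it misses
$V\times V$ when $V$ is small. This gives~(\ref{it:shrink}). For~(\ref{it:subgpd}), choose an open
neighbourhood $W=W\inv\subseteq K$ of $y$ with $WW\subseteq K$. For small $V$ we have
$V\subseteq W$ and, by~(\ref{it:shrink}), $N=W\cap G^V_V$. So $N$ is open, contains $V$ and is
closed under inversion, and $NN\subseteq WW\cap G^V_V\subseteq N$.
\end{proof}

Thus the sets $\gamma\inv K\gamma$ of Definition~\ref{dfn:main} will often be compact open
subgroups. For these we may pass from irreducible representations to arbitrary ones.

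\begin{lemma}\label{lem:irreducible}
Let $\Ff$ be a family of compact open subgroups of a locally compact group $H$. If every
irreducible unitary representation of $H$ has a nonzero vector fixed by some member of $\Ff$, then
so does every nonzero unitary representation.
\end{lemma}
\begin{proof}
The normalised characteristic function of $F\in\Ff$ is a projection $p_F\in C^*(H)$, and it acts in
each representation as the projection onto the $F$-fixed vectors. By hypothesis no primitive ideal
contains every $p_F$. Hence no proper ideal does.
\end{proof}

We say that the isotropy is \emph{continuous at $y$} if $r(O\cap\Iso(G))$ is a neighbourhood of $y$
for every open $O\subseteq G$ that meets $G^y_y$. The following is a standard application of
Baire's theorem.

\begin{lemma}\label{lem:Baire}
The isotropy is continuous at every point of a dense $G_\delta$ subset of $\go$.
\end{lemma}
\begin{proof}
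Choose compact sets $C_n\subseteq G$ such that each open set is the union of those $C_n$ that it
contains. The sets $Z_n=r(C_n\cap\Iso(G))$ are closed, so their boundaries are closed and nowhere
dense. Suppose that $y$ is in none of these boundaries, that $O$ is open, and that
$h\in O\cap G^y_y$. Choose $n$ with $h\in C_n\subseteq O$. Then $y$ belongs to $Z_n$, hence to its
interior, and $Z_n\subseteq r(O\cap\Iso(G))$.
\end{proof}

\section{Simplicity of the full \texorpdfstring{$C^*$}{C*}-algebra}\label{sec:Cstar}

Our main result is the following.

\begin{theorem}\label{thm:main}
For a second-countable, locally compact, Hausdorff groupoid $G$ with a Haar system, the algebra
$C^*(G)$ is simple if and only if the following four conditions hold:
\begin{enumerate}
\item\label{it:wcp} $C^*(G)=C^*_r(G)$;
\item\label{it:tp} $G$ is topologically principal;
\item\label{it:min} $G$ is minimal; and
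\item\label{it:rec} $G$ is spectrally recurrent.
\end{enumerate}
\end{theorem}

We prove necessity by testing on representations induced from the isotropy groups. These are well
known (see \cite{Toolkit}), but we need a concrete model for them. Fix $x\in\go$ and a nonzero
unitary representation $\sigma$ of $H=G^x_x$ on $\Hh_\sigma$. Let $dh$ be a left Haar measure on
$H$, and let $\delta$ be the modular function, so that
$\int\phi(h\inv)\delta(h)\inv\,dh=\int\phi(h)\,dh$. Since $H$ acts freely and properly on the right
of $G_x$, there is a Bruhat function: a continuous $\beta:G_x\to[0,\infty)$ such that
$\int_H\beta(\gamma h)\,dh=1$ for all $\gamma$, and $\supp\beta\cap CH$ is compact for all compact
$C\subseteq G_x$. Let $\Ee_\sigma$ be the space of continuous functions $\Phi:G_x\to\Hh_\sigma$
which vanish off $CH$ for some compact $C$ and satisfy
\begin{equation}\label{eq:equiv}
\Phi(\gamma h)=\delta(h)^{1/2}\sigma(h)\inv\Phi(\gamma)\quad\text{for }\gamma\in G_x,\ h\in H.
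\end{equation}
We give $\Ee_\sigma$ the inner product
$(\Phi\mid\Psi)=\int\beta(\gamma)(\Phi(\gamma)\mid\Psi(\gamma))\,d\lambda_x(\gamma)$, and define
$f*\Phi$ by~\eqref{eq:conv}.

\begin{prop}\label{prp:induced}
There is a representation $\pi_{x,\sigma}$ of $C^*(G)$ on the completion of $\Ee_\sigma$ such that
$\pi_{x,\sigma}(f)\Phi=f*\Phi$ for $f\in C_c(G)$ and $\Phi\in\Ee_\sigma$. Every neighbourhood of $x$
in $G$ contains the support of some $f\in C_c(G)$ with $\pi_{x,\sigma}(f)\neq0$.
\end{prop}
\begin{proof}
Right invariance of $\lambda_x$ and Fubini's theorem show that convolution makes $\Ee_\sigma$ a left
$C_c(G)$-module. Suppose that $F$ is a Borel function on $G_x\times G_x$ with
$F(\gamma h,\alpha h)=\delta(h)F(\gamma,\alpha)$. Then
\begin{equation}\label{eq:swap}
\iint\beta(\gamma)F(\gamma,\alpha)\,d\lambda_x(\gamma)\,d\lambda_x(\alpha)
=\iint\beta(\alpha)F(\gamma,\alpha)\,d\lambda_x(\gamma)\,d\lambda_x(\alpha)
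\end{equation}
whenever $F\ge0$ or the left side converges absolutely. To see this, insert
$1=\int\beta(\alpha h)\,dh$ on the left and translate both variables by $h\inv$. Taking
$F(\gamma,\alpha)=f(\gamma\alpha\inv)(\Phi(\alpha)\mid\Psi(\gamma))$ gives
$(f*\Phi\mid\Psi)=(\Phi\mid f^**\Psi)$. The Cauchy--Schwarz inequality and~\eqref{eq:swap} give
\begin{align*}
|(f*\Phi\mid\Psi)|^2
&\le\Big(\iint\beta(\gamma)|f(\gamma\alpha\inv)|\,\|\Psi(\gamma)\|^2\Big)
\Big(\iint\beta(\alpha)|f(\gamma\alpha\inv)|\,\|\Phi(\alpha)\|^2\Big)\\
&\le\|f\|_I^2\|\Psi\|^2\|\Phi\|^2.
\end{align*}
This proves the first assertion. For the second, fix $v\neq0$ in $\Hh_\sigma$ and a nonnegative
$\phi\in C_c(G_x)$ with $\phi(x)>0$. Then
$\Phi(\gamma)=\int_H\phi(\gamma h)\delta(h)^{-1/2}\sigma(h)v\,dh$ defines an element of $\Ee_\sigma$,
and $\Phi(x)\ne0$ if $\supp\phi$ is small enough. Hence $(f*\Phi)(x)\neq0$ whenever $f\ge0$,
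$f(x)>0$ and $\supp f$ is small enough.
\end{proof}

When $G$ is not \'etale, $\|bf\|$ may tend to zero as the support of a bump function $b$ shrinks to
a unit $y$, even though $f(y)\ne0$. The next lemma says that no other function decays more slowly.

\begin{lemma}\label{lem:compare}
Let $f,g\in C_c(G)$ and $y\in\go$, and suppose that $f(y)\neq0$. There are a constant $M>0$ and an
open neighbourhood $V_0$ of $y$ in $\go$ such that $\|bg\|\le M\|bf\|_r$ for all nonnegative
$b\in C_c(V_0)$.
\end{lemma}
\begin{proof}
Since $(f*f^*)(y)=\lambda^y(|f|^2)>0$, there are $c>0$ and an open neighbourhood $W$ of $y$ in $G$ on
which $|f*f^*|\ge c$. Put $M_1=c^{-2}\big\||f|^2\big\|_I$. Applying $\Ind_z(bf)$ to the vector
$f^*|_{G_z}$ shows that
\begin{equation}\label{eq:lower}
\int_W b(r(\gamma))^2\,d\lambda_z(\gamma)\le M_1\|bf\|_r^2
\end{equation}
for all $z\in\go$ and all nonnegative $b\in C_c(\go)$.

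Each point of $G^y$ has an open neighbourhood $O$ with $OO\inv\subseteq W$. Cover $G^y\cap\supp g$
by finitely many such sets $O_1,\dots,O_n$, and let $V_0$ be the complement of
$r(\supp g\setminus\bigcup_iO_i)$. Fix a nonnegative $b\in C_c(V_0)$, so that $b^2g$ vanishes off
$\bigcup_iO_i$. If $z\in\go$ and $O_i\cap G_z$ contains a point $\alpha$, then
$(O_i\cap G_z)\alpha\inv\subseteq W$. So right invariance and~\eqref{eq:lower} give
\[
\int_{O_i}b(r(\gamma))^2\,d\lambda_z(\gamma)\le\int_Wb(r(\gamma))^2\,d\lambda_{r(\alpha)}(\gamma)
\le M_1\|bf\|_r^2 .
\]
Hence $\lambda_z(|b^2g|)\le nM_1\|g\|_\infty\|bf\|_r^2$ for all $z$. The function
$(bg)^**(bg)=g^**(b^2g)$ is self-adjoint, so its $I$-norm can be computed using the $\lambda_z$
alone. Therefore
\[
\|bg\|^2\le\sup_z\lambda_z(|g^**(b^2g)|)\le\|g\|_I\sup_z\lambda_z(|b^2g|)
\le nM_1\|g\|_I\|g\|_\infty\|bf\|_r^2.\qedhere
\]
\end{proof}

We write $1$ for the trivial representation of a group. For \'etale $G$, the representation
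$\pi_{y,1}$ is the orbit representation of \cite[Proposition~5.2]{BCFS}.

\begin{prop}\label{prp:principal}
Suppose that the isotropy is continuous at $y$ and that $\pi_{y,1}$ is faithful. Then
$G^y_y=\{y\}$.
\end{prop}
\begin{proof}
Suppose that $H=G^y_y$ is nontrivial, and let $\delta$ be its modular function. We first find
$h\in H\setminus\{y\}$ with the following property.
\begin{itemize}
\item[($*$)] For each neighbourhood $O$ of $h$ there is an open neighbourhood $V$ of $y$ in $\go$
such that, for each $\gamma\in G_y^V$, some $k\in O\cap G^{r(\gamma)}_{r(\gamma)}$ satisfies
$\delta(\gamma\inv k\gamma)=1$.
\end{itemize}
If $H$ is abelian, then $\delta\equiv1$ and any $h\neq y$ will do, by continuity of the isotropy.
Otherwise let $h=h_1h_2h_1\inv h_2\inv$ be a nontrivial commutator. For all $z$ near $y$, the group
$G^z_z$ contains elements close to $h_1$ and to $h_2$, and their commutator $k$ then lies in $O$.
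Since $\delta$ is trivial on commutators, ($*$) holds.

Choose $f_1\in C_c(G)$ with $f_1(y)=1$ and $f_1(h\inv)=0$. By the Tietze theorem there is
$f_2\in C_c(G)$ with $f_2(h\eta)=f_1(\eta)$ for all $\eta\in G^y$. Then $f:=f_2-f_1$ satisfies
$f(y)=-1$. Fix a compact neighbourhood $O_0$ of $h$, and a nonnegative $g\in C_c(G)$ which equals
$1$ on the compact set $C=\supp f_1\cup O_0\inv\supp f_2$. Take $M$ and $V_0$ from
Lemma~\ref{lem:compare}, and put $\varepsilon=1/(2M)$.

There is a neighbourhood $O\subseteq O_0$ of $h$ such that
\begin{equation}\label{eq:close}
|f_2(k\eta)-f_1(\eta)|\le\varepsilon g(\eta)\quad\text{for all }k\in O\text{ and }\eta\in G^{s(k)}.
\end{equation}
Indeed, the left side vanishes for $k\in O_0$ and $\eta\notin C$. So if there were no such $O$, we
could find $k_n\to h$ and $\eta_n\to\eta\in C\cap G^y$ with
$|f_2(k_n\eta_n)-f_1(\eta_n)|>\varepsilon$, contradicting $f_2(h\eta)=f_1(\eta)$.

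Choose $V\subseteq V_0$ as in ($*$). Fix $\Phi\in\Ee_1$ and $\gamma\in G_y^V$, and let $k$ be as
in ($*$). For $\eta\in G^{r(\gamma)}$ we have
$\eta\inv k\inv\gamma=(\eta\inv\gamma)(\gamma\inv k\gamma)\inv$, so~\eqref{eq:equiv} gives
$\Phi(\eta\inv k\inv\gamma)=\Phi(\eta\inv\gamma)$. Substituting $k\eta$ for $\eta$ in the integral
defining $f_2*\Phi$, we obtain
\[
|(f*\Phi)(\gamma)|
=\Big|\int\big(f_2(k\eta)-f_1(\eta)\big)\Phi(\eta\inv\gamma)\,d\lambda^{r(\gamma)}(\eta)\Big|
\le\varepsilon\,(g*|\Phi|)(\gamma)
\]
by~\eqref{eq:close}. Now fix a nonnegative $b\in C_c(V)$ with $b(y)=1$. Then
$|(bf)*\Phi|\le\varepsilon\,(bg)*|\Phi|$ on all of $G_y$. Since $|\Phi|$ belongs to $\Ee_1$ and has
the same norm as $\Phi$, it follows that
\[
\|\pi_{y,1}(bf)\|\le\varepsilon\|bg\|\le\varepsilon M\|bf\|_r\le\tfrac12\|bf\|.
\]
As $bf\neq0$, the representation $\pi_{y,1}$ is not isometric, and so it is not faithful.
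\end{proof}

\begin{prop}\label{prp:recurrent}
Suppose that $\pi_{x,\sigma}$ is faithful. Let $K\subseteq G$ be compact, and let $U\subseteq\go$ be
an open set containing a unit $y$ with trivial isotropy. Then there is $\gamma\in G_x^U$ such that
$\sigma(\gamma\inv K\gamma)$ fixes a nonzero vector.
\end{prop}
\begin{proof}
We may enlarge $K$ to a compact neighbourhood of $y$. Choose $V\subseteq U$ and $N=K\cap G^V_V$ as in
Lemma~\ref{lem:local}(\ref{it:subgpd}), and $b\in C_c(V)$ with $b(y)=1$. Define
$f(\eta)=b(r(\eta))b(s(\eta))$ for $\eta\in N$, and $f(\eta)=0$ otherwise. Then $f$ vanishes off a
compact subset of the open set $N$, so it is a nonzero element of $C_c(G)$. Hence there are
$\Phi\in\Ee_\sigma$ and $\gamma\in G_x$ such that $v:=(f*\Phi)(\gamma)\neq0$. Necessarily
$z:=r(\gamma)$ lies in $V$.

Let $k\in K\cap G^z_z=N^z_z$ and put $h=\gamma\inv k\gamma$. Since $f(k\eta)=f(\eta)$ for all
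$\eta\in G^z$, we have
\[
v=(f*\Phi)(k\gamma)=(f*\Phi)(\gamma h)=\delta(h)^{1/2}\sigma(h)\inv v.
\]
Taking norms gives $\delta(h)=1$, and so $\sigma(h)v=v$.
\end{proof}

We turn to sufficiency. The strategy of localising a disintegrated representation near a unit goes
back to work on the Effros--Hahn conjecture \cite{GR,Ren91}. The difficulty is that small isotropy
subgroups can cause cancellation in~\eqref{eq:disint}, and Claim~\ref{clm:section} is what allows us
to avoid this.

\begin{prop}\label{prp:uniqueness}
Suppose that $G$ is spectrally recurrent. Let $\pi$ be a nondegenerate representation of $C^*(G)$ on
a separable Hilbert space, and let $y$ be a unit with trivial isotropy in the support of $\pi$. Then
$\ker\pi\subseteq\ker\Ind_y$.
\end{prop}
\begin{proof}
Disintegrate $\pi$ as in~\eqref{eq:disint}, and fix a compact neighbourhood $K$ of $y$ in $G$. Let
$V$ and $N=K\cap G^V_V$ be as in Lemma~\ref{lem:local}(\ref{it:subgpd}). Note that $\mu(V)>0$.

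\begin{claim}\label{clm:section}
There is a bounded Borel section $\xi$ of $(\Hh_z)_{z\in V}$, not almost everywhere zero, such that
$L_\gamma\xi(s(\gamma))=\xi(r(\gamma))$ for all $\gamma\in N$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{clm:section}]
Choose a sequence of bounded Borel sections $\zeta_j$ whose values are total in every fibre, and a
dense sequence $(c_i)$ in $C_0(V)$. For $z\in V$ put
\[
\xi_{ij}(z)=\int_{N^z}c_i(s(\eta))L_\eta\zeta_j(s(\eta))\,d\lambda^z(\eta).
\]
These are Borel sections, and they are bounded because $\sup_z\lambda^z(K)<\infty$. They have the
required invariance because $\gamma N^{s(\gamma)}=N^{r(\gamma)}$ for $\gamma\in N$. So
\[
B=\{z\in V:\xi_{ij}(z)\ne0\text{ for some }i,j\}
\]
is an $N$-invariant Borel set, and it suffices to prove that $\mu(B)>0$.

We first show that if $z\in V\setminus B$ and $v\in\Hh_z$ is fixed by $N^z_z$, then $v=0$. Define
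$\psi_j(\eta)=(L_\eta\zeta_j(s(\eta))\mid v)$ for $\eta\in N^z$. These functions are bounded, and
$\psi_j(k\eta)=\psi_j(\eta)$ for $k\in N^z_z$. Since $z\notin B$, we have
$\int_{N^z}(c\circ s)\psi_j\,d\lambda^z=0$ for all $c\in C_0(V)$. The map $s:N^z\to V$ is proper,
because the preimage of a compact set $C$ is $K\cap G^z_C$, and its fibres are the orbits of the
compact group $N^z_z$. So for each $\phi\in C_c(N^z)$, the Tietze theorem shows that the average of
the left translates of $\phi$ over $N^z_z$ has the form $c\circ s$ with $c\in C_c(V)$. Hence
\[
\int_{N^z}\phi\,\psi_j\,d\lambda^z=\int_{N^z}(c\circ s)\psi_j\,d\lambda^z=0.
\]
Thus each $\psi_j$ vanishes almost everywhere. Since $N^z$ is a nonempty open subset of $G^z$, there
is a point $\eta\in N^z$ at which all of the $\psi_j$ vanish. Then $L_\eta\inv v$ is orthogonal to a
total set, and so $v=0$.

Now suppose that $\mu(B)=0$. Then $\nu(G^B)=0$, so quasi-invariance gives $\lambda_x(G^B)=0$ for
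almost all $x$. Choose such an $x$ in $V$ with $\Hh_x\ne0$. The sets $\gamma\inv K\gamma$ for
$\gamma\in G_x^V$ are compact open subgroups of $G^x_x$. By spectral recurrence and
Lemma~\ref{lem:irreducible}, there is $\gamma\in G_x^V$ such that $\gamma\inv K\gamma$ fixes a nonzero
vector $w\in\Hh_x$. Put $z=r(\gamma)$. Then $L_\gamma w$ is fixed by $N^z_z$, so $z\in B$ by the
preceding paragraph. Since $B$ is $N$-invariant, the nonempty open subset $N_z\gamma$ of $G_x$ is
contained in $G^B$. This contradicts $\lambda_x(G^B)=0$.
\end{proof}

Choose a nonnegative $b\in C_c(V)$ such that the section $b\xi$, extended by zero, is a nonzero
vector in $\int^\oplus\Hh_x\,d\mu(x)$. Consider the positive measure
\[
d\rho(\gamma)=1_N(\gamma)\,b(r(\gamma))\,b(s(\gamma))\,\|\xi(r(\gamma))\|^2\,
\Delta(\gamma)^{-1/2}\,d\nu(\gamma).
\]
It is finite because $\int_K\Delta^{-1/2}\,d\nu\le\nu(K)^{1/2}\nu\inv(K)^{1/2}$. It is nonzero
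because whenever $b(z)>0$, the function $b\circ s$ is positive on a nonempty open subset of $N^z$.
Put $\theta_V=\rho(N)^{-1/2}b\xi$ and $\rho_V=\rho/\rho(N)$. By~\eqref{eq:disint} and the invariance
of $\xi$, every $F\in C_c(G)$ with $\supp F\cap G^V_V\subseteq K$ satisfies
\[
(\pi(F)\theta_V\mid\theta_V)=\int F\,d\rho_V.
\]
Now fix $F\in C_c(G)$ and let $V$ shrink to $y$. By Lemma~\ref{lem:local}(\ref{it:shrink}), the
condition on $\supp F$ eventually holds, and the probability measure $\rho_V$ is eventually
concentrated in any given neighbourhood of $y$. So $(\pi(F)\theta_V\mid\theta_V)\to F(y)$. Taking
$F=g^**g$, we find that $\|\pi(g)\theta_V\|\to\|g\|_{L^2(G_y)}$ for every $g\in C_c(G)$. Hence for
$f,g\in C_c(G)$,
\[
\|f*g\|_{L^2(G_y)}=\lim_V\|\pi(f)\pi(g)\theta_V\|\le\|\pi(f)\|\,\|g\|_{L^2(G_y)}.
\]
So $\|\Ind_y(a)\|\le\|\pi(a)\|$ for all $a\in C_c(G)$, and by continuity for all $a\in C^*(G)$.
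\end{proof}

By Remark~\ref{rmk:Renault}, the next result contains Renault's criterion for simplicity of
$C^*_r(G)$. Example~\ref{ex:finite} shows that it is strictly more general.

\begin{cor}\label{cor:reduced}
Suppose that $G$ is topologically principal, minimal and spectrally recurrent. Then every proper
ideal of $C^*(G)$ is contained in the kernel of the quotient map onto $C^*_r(G)$. In particular,
$C^*_r(G)$ is simple.
\end{cor}
\begin{proof}
A proper ideal $I$ is the kernel of a nonzero nondegenerate representation on a separable Hilbert
space. The support of this representation is nonempty, closed and invariant, so it is $\go$.
Proposition~\ref{prp:uniqueness} gives $I\subseteq\ker\Ind_y$ for a dense set of units $y$, and
these representations determine the reduced norm.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If (\ref{it:wcp})--(\ref{it:rec}) hold, then $C^*(G)$ is simple by Corollary~\ref{cor:reduced}.

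Conversely, suppose that $C^*(G)$ is simple. Its quotient maps onto $C^*_r(G)$, and onto $C^*(G_D)$
for nonempty closed invariant $D$, are then injective. This gives (\ref{it:wcp})
and~(\ref{it:min}). Each $\pi_{x,\sigma}$ is nonzero by Proposition~\ref{prp:induced}, and hence
faithful. So (\ref{it:tp}) follows from Lemma~\ref{lem:Baire} and Proposition~\ref{prp:principal}.
Every nonempty open subset of $\go$ therefore contains a unit with trivial isotropy, and
(\ref{it:rec}) follows from Proposition~\ref{prp:recurrent}.
\end{proof}

The same propositions remove the hypotheses that $G$ be \'etale and amenable from
\cite[Corollary~5.9]{BCFS}.

\begin{cor}\label{cor:ideals}
The following are equivalent:
\begin{enumerate}
\item\label{it:all ideals} every ideal of $C^*(G)$ has the form $I_D$ for a closed invariant set
$D\subseteq\go$;
\item\label{it:residual} $G$ is spectrally recurrent, and for each closed invariant
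$D\subseteq\go$, the groupoid $G_D$ is topologically principal and $C^*(G_D)=C^*_r(G_D)$.
\end{enumerate}
\end{cor}
\begin{proof}
Write $J_D=\bigcap_{x\in D}\ker\Ind_x$ for the kernel of $C^*(G)\to C^*_r(G_D)$. Then
$I_D\subseteq J_D$, with equality if and only if $C^*(G_D)=C^*_r(G_D)$.

Assume~(\ref{it:residual}). Given a proper ideal, write it as $\ker\pi$ with $\pi$ nondegenerate on a
separable space, and let $D$ be the support of $\pi$. The units with trivial isotropy are dense in
$D$, so Proposition~\ref{prp:uniqueness} gives $I_D\subseteq\ker\pi\subseteq J_D=I_D$.

Assume~(\ref{it:all ideals}). Each of $\Ind_x$ and $\pi_{x,\sigma}$ is nonzero on functions supported
arbitrarily close to $x$. So if its kernel contains $I_E$, then $x\in E$. In particular, writing
$J_D=I_E$ we get $D\subseteq E$, and hence $J_D=I_D$. Likewise, if $D=\overline{[x]}$, then
$\ker\pi_{x,\sigma}=I_D$. In other words, the representation of $C^*(G_D)$ induced from $\sigma$ is
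faithful.

Fix $x\in\go$ and put $D=\overline{[x]}$. The saturation of each nonempty relatively open subset of
$D$ is open in $D$ and contains $[x]$. So the units $y$ with $\overline{[y]}=D$ form a dense
$G_\delta$ in $D$. By Lemma~\ref{lem:Baire}, those at which the isotropy of $G_D$ is also continuous
are dense in $D$, and they have trivial isotropy by Proposition~\ref{prp:principal} applied to $G_D$.
Thus $G_D$ is topologically principal. Since every closed invariant set is a union of orbit
closures, the same is true for all closed invariant sets. Finally, Proposition~\ref{prp:recurrent}
applied to $G_D$ gives the condition of Definition~\ref{dfn:main} at $x$.
\end{proof}

\section{Examples}\label{sec:examples}

We show first that spectral recurrence cannot be omitted from Theorem~\ref{thm:main}, and that it
really does depend on representation theory. If a group $\Gamma$ acts on a space $X$, we write
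$\Gamma\ltimes X$ for the groupoid $\Gamma\times X$ with $s(a,x)=x$ and $r(a,x)=ax$. Its full
$C^*$-algebra is $C_0(X)\rtimes\Gamma$. Arimoto observed that a topologically free action of a compact
group can fail to have the intersection property \cite[Example~3.5]{Ari}. Our example produces a
similar obstruction in a minimal system.

\begin{example}[Spectral recurrence]\label{ex:finite}
Let $H$ be a finite group with subgroups $F_0,\dots,F_{m-1}$. We construct a minimal action of a
second-countable, amenable, totally disconnected group $\Gamma$ on a compact metrisable space $X$ such
that $G=\Gamma\ltimes X$ is topologically principal, and such that $C^*(G)$ is simple if and only if
\begin{itemize}
\item[($\dagger$)] every irreducible representation of $H$ has a nonzero vector fixed by one of the
groups $F_i$.
\end{itemize}

Let $Y=\prod_{n\ge1}\ZZ/2$ and $\Lambda=\bigoplus_{n\ge1}\ZZ/2\subseteq Y$, and let $\Lambda$ act on
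the compact group $P=H^\Lambda$ by shifting coordinates. For $y\in\Lambda$ let $H_y\subseteq P$ be the
copy of $H$ in coordinate $y$, and for $y\in Y\setminus\Lambda$ let $H_y$ be the trivial subgroup. The
set $\{(y,p):p\in H_y\}$ is closed in $Y\times P$, because $p_n\to e$ whenever $p_n\in H_{y_n}$ and
the $y_n$ are distinct. So the space $X$ obtained from $Y\times P$ by identifying $(y,p)$ with
$(y,p')$ whenever $p\inv p'\in H_y$ is compact and metrisable. The group $P\rtimes\Lambda$ acts
continuously on $X$ by
\[
(q,g)[y,p]=[y+g,\,q(g\cdot p)].
\]
Every orbit is dense, and the stabiliser of $[y,p]$ is $H_y$.

For $t\in\Lambda$, let $\ell(t)$ be the position of the last nonzero coordinate of $t$, with
$\ell(0)=0$. Put $S_t=F_{\ell(t)\bmod m}$, and let
\[
P_0=\{p\in P:p_t\in S_t\text{ for all but finitely many }t\},
\]
topologised so that $Q=\prod_tS_t$ is a compact open subgroup. Since $S_{t+g}=S_t$ whenever
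$\ell(t)>\ell(g)$, the group $\Lambda$ acts on $P_0$ by continuous automorphisms. Let
$\Gamma=P_0\rtimes\Lambda$. It is amenable, because $P_0$ is an increasing union of compact open
subgroups. The inclusion of $\Gamma$ in $P\rtimes\Lambda$ is continuous with dense range, so $\Gamma$
acts minimally on $X$. The stabilisers are still the groups $H_y$, so $G$ is topologically principal.
By Theorem~\ref{thm:main}, it remains to show that spectral recurrence is equivalent to ($\dagger$).

Only the units $x=[t,p]$ with $t\in\Lambda$ need be considered. Every compact subset of $G$ lies in a
set $K=C\times X$ with $C\subseteq\Gamma$ compact. Let $\gamma=((q,g),x)$ and $u=t+g$. When $H_t$ and
$H_u$ are identified with $H$, the set $\gamma\inv K\gamma$ is a conjugate of $C\cap H_u$. Taking
$C=Q$, so that $C\cap H_u=S_u$, we see that spectral recurrence implies ($\dagger$).

Conversely, assume ($\dagger$). Fix $\sigma$, $C$ and a neighbourhood $U$ of $x$, and choose $i$ such
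that $\sigma(F_i)$ fixes a nonzero vector. The preimage of $U$ in $Y\times P$ contains a nonempty open
rectangle $U_1\times U_2$. Compactness of $C$ gives $C\cap H_u\subseteq S_u$ for all but finitely many
$u\in\Lambda$, and $\ell$ takes every sufficiently large value on $U_1\cap\Lambda$. So there is
$u\in U_1\cap\Lambda$ with $C\cap H_u\subseteq S_u=F_i$. Put $g=u-t$, and choose $q\in P_0$ with
$q(g\cdot p)\in U_2$. Then $r(\gamma)\in U$, and $\gamma\inv K\gamma$ lies in a conjugate of $F_i$, so
it fixes a nonzero vector.

In particular, if $m=1$ and $F_0=H=\ZZ/2$, then $G$ is amenable, minimal and topologically principal,
but $C^*(G)$ is not simple. If $H=(\ZZ/2)^2$, then $C^*(G)$ is simple when the $F_i$ are all three
subgroups of order two, and is not simple when they are only two of them. In both of these cases every
open subgroup of $\Gamma$ meets all but finitely many of the groups $H_u$, $u\in\Lambda$, nontrivially.
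So no compact open subgroup acts freely, and the isotropy is nowhere discretely trivial. Hence neither
of the sufficient conditions in \cite{Ren91,Ari} is necessary.
\end{example}

Next we ask whether condition~(\ref{it:wcp}) of Theorem~\ref{thm:main} can be replaced by amenability.
It can for \'etale groupoids that are strongly amenable at infinity \cite{Kranz}, and for actions of
exact groups \cite{BEW}; see \cite{AD} for a survey of this problem. In general it cannot. Our
construction combines two known ideas. One is the use of finite quotients of a free group in
\cite{Willett,AFS}, which builds on \cite{HLS}. The other is Dadarlat's method of embedding a
residually finite-dimensional $C^*$-algebra in a simple inductive limit \cite{Dad}. A minimal \'etale
groupoid with a related feature, an isotropy group carrying an exotic $C^*$-norm, appears in
\cite{Bol}.

\begin{example}[Amenability]\label{ex:wcp}
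We construct a second-countable, Hausdorff, principal, \'etale groupoid $G$, with unit space a Cantor
set, such that $C^*(G)$ is simple and contains $C^*(\FF_2)$.

For $n\ge0$, let $\Gamma_n$ be the intersection of the subgroups of $\FF_2$ of index at most $n+1$. These
are decreasing normal subgroups of finite index with trivial intersection, and every subgroup of finite
index contains one of them. Lubotzky and Shalom proved that the representations of a finitely generated
free group which factor through finite quotients are dense in its unitary dual \cite[Theorem~2.2]{LS}.
So if $\tau_{n,m}$ denotes the representation of $\Gamma_n$ on $\ell^2(\Gamma_n/\Gamma_m)$, then
\begin{equation}\label{eq:FD}
\textstyle\bigoplus_{m>n}\tau_{n,m}\text{ is faithful on }C^*(\Gamma_n).
\end{equation}

For $n\ge1$, let $T_n$ be a set of representatives for $\Gamma_{n-1}/\Gamma_n$, and put
$E_n=T_n\times\{0,1\}$. Let $W_n=E_1\times\dots\times E_n$ and $X_n=\prod_{k>n}E_k$. We regard their
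elements as words, with $W_0$ consisting of the empty word. Given $g\in\Gamma_{n-1}$ and $t\in T_n$,
write $gt=t'g'$ with $t'\in T_n$ and $g'\in\Gamma_n$. The recursive formulas
\[
g\cdot\big((t,0)w\big)=(t',0)(g'\cdot w)\qquad\text{and}\qquad g\cdot\big((t,1)w\big)=(t',1)w
\]
define an action of each $\Gamma_n$ on $X_n$ by homeomorphisms. Indeed, the first $j$ letters of
$g\cdot w$ depend only on the first $j$ letters of $w$, and the group law follows by induction on $j$.

For $u,v\in W_n$ and $g\in\Gamma_n$, let $Z(v,g,u)$ be the set of germs of the partial homeomorphism
$uw\mapsto v(g\cdot w)$ of $X_0$. We have $Z(v,g,u)Z(u,h,u')=Z(v,gh,u')$, and each such set at level $n$
is a finite disjoint union of such sets at level $n+1$. So their union $G$, with the germ topology, is a
second-countable \'etale groupoid over $X_0$, and they form a base of compact open bisections.

To see that $G$ is Hausdorff and principal, let $g\in\Gamma_n$ be nontrivial, say
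$g\in\Gamma_{m-1}\setminus\Gamma_m$ with $m>n$. For $n<k<m$ and $t\in T_k$ we have $gt=t(t\inv gt)$, and
$t\inv gt$ again lies in $\Gamma_{m-1}\setminus\Gamma_m$. On the other hand, an element of
$\Gamma_{m-1}\setminus\Gamma_m$ moves every coset $t\Gamma_m$. Hence $g$ fixes $w\in X_n$ if and only if
one of the letters $w_{n+1},\dots,w_{m-1}$ has second coordinate $1$. So each of our partial
homeomorphisms has a clopen set of fixed points. It follows that all isotropy is trivial and that $\go$
is closed in $G$, which means that $G$ is Hausdorff.

Let $M_{W_n}$ be the matrix algebra with matrix units $e_{v,u}$ indexed by $W_n$. There are unital
homomorphisms
\[
\phi_n:M_{W_n}\otimes C^*(\Gamma_n)\to C^*(G),\qquad\phi_n(e_{v,u}\otimes g)=1_{Z(v,g,u)},
\]
and their ranges increase and have dense union. Fix $m>n$, and let $R$ be the set of words
$\omega=(t_{n+1},0)\cdots(t_{m-1},0)(t_m,1)$. The map $\omega\mapsto t_{n+1}\cdots t_m\Gamma_m$ identifies
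$R$ with $\Gamma_n/\Gamma_m$, and then $g\cdot(\omega w)=(g\omega)w$ for $g\in\Gamma_n$ and $w\in X_m$. So
the characteristic function $p$ of $W_nRX_m\subseteq X_0$ satisfies
\[
\phi_n(e_{v,u}\otimes g)\,p=\sum_{\omega\in R}\phi_m(e_{v(g\omega),\,u\omega}\otimes1).
\]
That is, if we regard $M_{W_n}\otimes M_R$ as a corner of $M_{W_m}$, then
$\phi_n(a)p=\phi_m\big((\id\otimes\tau_{n,m})(a)\otimes1\big)$ for all $a$.

Now let $\pi$ be any nonzero representation of $C^*(G)$. Since $M_{W_m}$ is simple and $\phi_m$ is unital,
$\pi\circ\phi_m$ is isometric on $M_{W_m}\otimes1$. Using~\eqref{eq:FD}, we obtain
\[
\|\pi(\phi_n(a))\|\ge\sup_{m>n}\|(\id\otimes\tau_{n,m})(a)\|=\|a\|\ge\|\phi_n(a)\|.
\]
So $\pi$ is isometric on a dense subalgebra, and $C^*(G)$ is simple. The same inequality shows that
$\phi_0$ embeds $C^*(\FF_2)$, which is not exact \cite{Was}. Hence $C^*(G)$ is not nuclear, and $G$ is not
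amenable, although it is minimal and $C^*(G)=C^*_r(G)$. Minimal groupoids are trivially inner exact in the
sense of \cite{AD}, so inner exactness together with $C^*(G)=C^*_r(G)$ does not imply amenability.
\end{example}

\begin{example}[The remaining conditions]
Principal groupoids are spectrally recurrent. So a two-point space satisfies every condition of
Theorem~\ref{thm:main} except~(\ref{it:min}). The action of $\FF_2$ on its profinite completion satisfies
every condition except~(\ref{it:wcp}), which fails because there is an invariant probability measure.

To isolate~(\ref{it:tp}), let $\Lambda=\bigcup_nGL_n(\ZZ/2)$ act on $A=\bigoplus_{n\ge1}\ZZ/2$ in the usual
way. Choose a free minimal action of $\Lambda$ on a compact metrisable space $Y$ \cite{HM}, and let $A$ act
trivially on $Y$. Then $G=(A\rtimes\Lambda)\ltimes Y$ is amenable and minimal, and every isotropy group is
$A$. Fix a character $\chi$ of $A$, a finite set $E\subseteq A$, and an open neighbourhood $U$ of a point
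$x\in Y$. Write $Y=\bigcup_{i=1}^ng_iU$ with $g_i\in\Lambda$. Since $\ker\chi$ has index at most two, there is
$g\in\Lambda$ with $g\inv g_iE\subseteq\ker\chi$ for all $i$. For some $i$, the element $g'=g_i\inv g$ then
satisfies $g'x\in U$ and $(g')\inv E\subseteq\ker\chi$. So $G$ is spectrally recurrent.
\end{example}

\section{Lie groupoids and transformation groups}\label{sec:Lie}

Example~\ref{ex:finite} depends on having small compact subgroups with large conjugates. When this cannot
happen, spectral recurrence follows from the other hypotheses. Recall that a locally compact group is
\emph{almost connected} if its quotient by the identity component is compact, and is a \emph{SIN group} if
the identity has a base of conjugation-invariant neighbourhoods.

\begin{prop}\label{prp:automatic}
Suppose that $G_D$ is topologically principal for every closed invariant $D\subseteq\go$, and that one of
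the following holds:
\begin{enumerate}
\item\label{it:etale} $G$ is \'etale;
\item\label{it:nocompact} no isotropy group of $G$ has a nontrivial compact open subgroup;
\item\label{it:Lie} $G$ is a Lie groupoid; or
\item\label{it:group} $G=\Gamma\ltimes X$, where $\Gamma$ is a Lie group, an almost connected group or a SIN
group.
\end{enumerate}
Then $G$ is spectrally recurrent.
\end{prop}
\begin{proof}
Fix $x$, $\sigma$, $K$ and an open set $U$ as in Definition~\ref{dfn:main}. Choose
$y\in U\cap\overline{[x]}$ with trivial isotropy, and $\gamma_n\in G_x^U$ such that
$z_n:=r(\gamma_n)\to y$. We may enlarge $K$ to a compact neighbourhood of $y$. By Lemma~\ref{lem:local},
the sets $F_n=K\cap G^{z_n}_{z_n}$ are eventually compact open subgroups of $G^{z_n}_{z_n}$, and they
eventually lie in any given neighbourhood of $y$. We must show that $\sigma(\gamma_n\inv F_n\gamma_n)$ fixes
a nonzero vector for some $n$. In cases (\ref{it:etale}) and~(\ref{it:nocompact}) this is clear, because
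$F_n$ is eventually trivial.

In case~(\ref{it:Lie}), choose coordinates $(z,v)$ near $y$ in which $s$ is the projection onto $z$ and the
units are given by $v=0$. Near $y$, the product of $(r(z,w),v)$ and $(z,w)$ has the form $(z,m(z,v,w))$,
where $m$ is smooth, $m(z,v,0)=v$ and $m(z,0,w)=w$. So $|m(z,v,v)|\ge\frac32|v|$ for $(z,v)$ close to $y$.
For large $n$, squaring an element of $F_n$ for which $|v|$ is maximal shows that $F_n$ is trivial.

In case~(\ref{it:group}), each neighbourhood $O$ of $e$ in $\Gamma$ admits a neighbourhood $O'$ of $e$ such
that all conjugates of any subgroup contained in $O'$ lie in $O$. This is clear for SIN groups, and for Lie
groups because they have no small subgroups. If $\Gamma$ is almost connected, the Gleason--Yamabe theorem
provides a compact normal subgroup inside $O$ with Lie quotient, and every sufficiently small subgroup lies
in it. Now fix a unit vector $v\in\Hh_\sigma$, and choose $O$ such that $\|\sigma(h)v-v\|\le\frac12$ for all
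$h\in O$ that fix $x$. For large $n$, the compact group $\gamma_n\inv F_n\gamma_n$ lies in $O\times\{x\}$.
Averaging $v$ over this group gives a nonzero fixed vector.
\end{proof}

\begin{cor}\label{cor:Lie}
Suppose that $G$ satisfies one of the conditions (\ref{it:etale})--(\ref{it:group}) of
Proposition~\ref{prp:automatic}. Then $C^*(G)$ is simple if and only if $C^*(G)=C^*_r(G)$, the groupoid $G$
is minimal, and some unit has trivial isotropy.
\end{cor}
\begin{proof}
The units with trivial isotropy form an invariant set. So a minimal groupoid has such a unit if and only if
it is topologically principal. Now apply Proposition~\ref{prp:automatic} and Theorem~\ref{thm:main}.
\end{proof}

For almost connected groups the criterion is entirely dynamical.

\begin{cor}
Let a second-countable, almost connected, locally compact group $\Gamma$ act on a second-countable, locally
compact, Hausdorff space $X$. Then $C_0(X)\rtimes\Gamma$ is simple if and only if the action is amenable and
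minimal and some point has trivial stabiliser.
\end{cor}
\begin{proof}
Almost connected groups are exact (see \cite[\S1]{AD}). An action of an exact group on $X$ is amenable if and
only if the full and reduced crossed products coincide \cite{BEW}. So the result follows from
Corollary~\ref{cor:Lie}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFS} V. Alekseev and M. Finn-Sell, \emph{Non-amenable principal groupoids with weak containment},
Int. Math. Res. Not. IMRN (2018), 2332--2340.

\bibitem{AD} C. Anantharaman-Delaroche, \emph{Amenability, exactness and weak containment property for
groupoids}, arXiv:2306.17613.

\bibitem{ADR} C. Anantharaman-Delaroche and J. Renault, \emph{Amenable groupoids}, Monographies de
L'Enseignement Math\'ematique, vol.~36, Geneva, 2000.

\bibitem{AS} R.~J. Archbold and J.~S. Spielberg, \emph{Topologically free actions and ideals in discrete
$C^*$-dynamical systems}, Proc. Edinburgh Math. Soc. \textbf{37} (1994), 119--124.

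\bibitem{Ari} R. Arimoto, \emph{Simplicity of crossed products of the actions of totally disconnected locally
compact groups on their boundaries}, arXiv:2312.15754.

\bibitem{Bol} P. Boldrini, \emph{A characterization of simplicity of reduced groupoid $C^*$-algebras},
arXiv:2609.21553.

\bibitem{BCFS} J. Brown, L.~O. Clark, C. Farthing and A. Sims, \emph{Simplicity of algebras associated to
\'etale groupoids}, Semigroup Forum \textbf{88} (2014), 433--452.

\bibitem{BEW} A. Buss, S. Echterhoff and R. Willett, \emph{Amenability and weak containment for actions of
locally compact groups on $C^*$-algebras}, Mem. Amer. Math. Soc. \textbf{301} (2024).

\bibitem{CEPSS} L.~O. Clark, R. Exel, E. Pardo, A. Sims and C. Starling, \emph{Simplicity of algebras
associated to non-Hausdorff groupoids}, Trans. Amer. Math. Soc. \textbf{372} (2019), 3669--3712.

\bibitem{Dad} M. Dadarlat, \emph{Nonnuclear subalgebras of AF algebras}, Amer. J. Math. \textbf{122} (2000),
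581--597.

\bibitem{GR} E.~C. Gootman and J. Rosenberg, \emph{The structure of crossed product $C^*$-algebras: a proof of
the generalized Effros--Hahn conjecture}, Invent. Math. \textbf{52} (1979), 283--298.

\bibitem{HLS} N. Higson, V. Lafforgue and G. Skandalis, \emph{Counterexamples to the Baum--Connes conjecture},
Geom. Funct. Anal. \textbf{12} (2002), 330--354.

\bibitem{HM} G. Hjorth and M. Molberg, \emph{Free continuous actions on zero-dimensional spaces}, Topology
Appl. \textbf{153} (2006), 1116--1131.

\bibitem{KKLRU} M. Kennedy, S.-J. Kim, X. Li, S. Raum and D. Ursu, \emph{The ideal intersection property for
essential groupoid $C^*$-algebras}, arXiv:2107.03980.

\bibitem{Kranz} J. Kranz, \emph{The weak containment problem for \'etale groupoids which are strongly amenable
at infinity}, J. Operator Theory \textbf{89} (2023), 349--360.

\bibitem{KM} B.~K. Kwa\'sniewski and R. Meyer, \emph{Essential crossed products for inverse semigroup actions:
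simplicity and pure infiniteness}, Doc. Math. \textbf{26} (2021), 271--335.

\bibitem{LS} A. Lubotzky and Y. Shalom, \emph{Finite representations in the unitary dual and Ramanujan groups},
Discrete geometric analysis, Contemp. Math., vol.~347, Amer. Math. Soc., 2004, 173--189.

\bibitem{MRW} P.~S. Muhly, J.~N. Renault and D.~P. Williams, \emph{Continuous-trace groupoid $C^*$-algebras.
III}, Trans. Amer. Math. Soc. \textbf{348} (1996), 3621--3641.

\bibitem{MW} P.~S. Muhly and D.~P. Williams, \emph{Renault's equivalence theorem for groupoid crossed products},
New York J. Math. Monographs, vol.~3, 2008.

\bibitem{Ren87} J. Renault, \emph{Repr\'esentation des produits crois\'es d'alg\`ebres de groupo\"ides},
J. Operator Theory \textbf{18} (1987), 67--97.

\bibitem{Ren91} J. Renault, \emph{The ideal structure of groupoid crossed product $C^*$-algebras},
J. Operator Theory \textbf{25} (1991), 3--36.

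\bibitem{vWW} D.~W. van Wyk and D.~P. Williams, \emph{The primitive ideal space of groupoid $C^*$-algebras for
groupoids with abelian isotropy}, arXiv:2108.02277.

\bibitem{Was} S. Wassermann, \emph{On tensor products of certain group $C^*$-algebras}, J. Funct. Anal.
\textbf{23} (1976), 239--254.

\bibitem{Willett} R. Willett, \emph{A non-amenable groupoid whose maximal and reduced $C^*$-algebras are the
same}, M\"unster J. Math. \textbf{8} (2015), 241--252.

\bibitem{Toolkit} D.~P. Williams, \emph{A tool kit for groupoid $C^*$-algebras}, Mathematical Surveys and
Monographs, vol.~241, Amer. Math. Soc., 2019.

\end{thebibliography}

\end{document}
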